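\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\re}{\operatorname{Re}}

\title[IBVP for KdV in $H^{-1}$]{The initial-boundary value problem for the Korteweg--de Vries equation in $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $s=-1$ is the exact threshold for well-posedness in $H^s$ of the KdV equation on the right half-line, the left half-line, and a line segment, with boundary data of the natural regularity. The endpoint is included, and on both half-lines the solutions are global. The proofs use the Gardner transform and estimates for time traces.
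\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega=(a,b)$ be the right half-line $\R^+$, the left half-line $\R^-$, or a segment $(0,L)$. We consider real-valued solutions of
\begin{equation}\label{E:ibvp}
\left\{
\begin{aligned}
&\partial_tu+\partial_x^3u+u\partial_xu=0 &&\text{in }\Omega\times(0,T),\\
&u(a,t)=f(t) &&\text{if }a>-\infty,\\
&u(b,t)=g_1(t),\quad \partial_xu(b,t)=g_2(t) &&\text{if }b<+\infty,\\
&u(x,0)=\phi(x) &&\text{in }\Omega.
\end{aligned}
\right.
\end{equation}
Throughout, any term attached to an infinite endpoint is to be deleted. The trace estimates of \cite{KPV91} for the Airy group lead to the data space
$$(\phi,f,g_1,g_2)\in\X^s_T=H^s(\Omega)\times H^{\frac{s+1}3}(0,T)\times H^{\frac{s+1}3}(0,T)\times H^{\frac s3}(0,T).$$
For $s<\frac12$ there are no compatibility conditions, and the \emph{test data}, those with all components in $C_c^\infty$, are dense.

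On the whole line the threshold is known: Killip and Vi\c{s}an \cite{KV19} proved global well-posedness in $H^{-1}(\R)$, and Molinet \cite{Mol11} proved ill-posedness below it. For \eqref{E:ibvp}, Holmer \cite{Hol06}, extending \cite{CK02}, proved local well-posedness on all three domains for $-\frac34<s<\frac32$, $s\ne\frac12$. For $\R^+$ see also \cite{BSZ06}. Bona, Sun and Zhang reached $s>-1$ on the segment \cite{BSZ09}, and on $\R^+$ for exponentially decaying data \cite{BSZ08}. Cavalcante \cite{Cav26} recently obtained $s=-\frac34$ on $\R^+$. Global well-posedness for $s\geq0$, with slightly smoother boundary data at the bottom of this range, is due to Faminskii \cite{Fam04,Fam07}. The survey \cite{CSZ18} asks whether the segment problem is well-posed for some $s\le-1$, and conjectures that it is ill-posed for $s<-1$.

We use the notion of solution in \cite[Definition 1.2]{Hol06}.

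\begin{definition}
A \emph{regular solution} is a solution in $C([0,T];H^3(\Omega))\cap C^1([0,T];L^2(\Omega))$. A \emph{mild solution} with data in $\X^s_T$ is a limit in $C([0,T];H^s(\Omega))$ of regular solutions whose data converge to the given data in $\X^s_T$. We write $u\in Z^s_T$ if
$$u\in C([0,T];H^s(\Omega))\cap C(\overline\Omega;H^{\frac{s+1}3}(0,T)),\qquad \partial_xu\in C(\overline\Omega;H^{\frac s3}(0,T)).$$
Convergence in the last two spaces is locally uniform in $x\in\overline\Omega$.
\end{definition}

For $s\ge-1$, elements of $Z^s_T$ are locally square integrable, so the equation and all its side conditions make sense for them. Our results are as follows.

\begin{theorem}\label{T:local}
Let $-1\le s<-\frac12$, and let $\Omega$ be any of the three domains. For each $R>0$ there is $T\in(0,1]$ such that, for all data in $\X^s_1$ of norm less than $R$ in $\X^{-1}_1$, the problem \eqref{E:ibvp} has a unique mild solution on $[0,T]$. It belongs to $Z^s_T$ and solves the equation in the sense of distributions. The data-to-solution map is continuous into $Z^s_T$, and it is Lipschitz if $\Omega$ is a segment.
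\end{theorem}

\begin{theorem}\label{T:global}
Let $\Omega=\R^\pm$, $-1\le s<\frac12$ and $T>0$. For all data in $\X^s_T$ the mild solution exists on $[0,T]$, and the data-to-solution map is continuous from $\X^s_T$ to $Z^s_T$.
\end{theorem}

\begin{theorem}\label{T:ill}
On each of the three domains there are $\phi_n\in C_c^\infty(\Omega)$, tending to $0$ in $H^s(\Omega)$ for every $s<-1$, such that the regular solutions with initial data $\phi_n$ and zero boundary data do not tend to $0$ in $\mathcal D'(\Omega\times(0,T))$ for any $T>0$.
\end{theorem}

Together with \cite{Hol06}, these theorems show that for $s<\frac32$, $s\neq\frac12$, the problem \eqref{E:ibvp} is locally well-posed if and only if $s\ge-1$. They settle the question and the conjecture of \cite{CSZ18} for the boundary conditions in \eqref{E:ibvp}. (The extra term $\partial_xu$ in that paper is removed on a segment by $u\mapsto u+1$.)

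We do not prove global existence on the segment. There, cnoidal waves give arbitrarily large stationary solutions with zero boundary data, so the boundary dissipation used for Theorem \ref{T:global} is not available.

\section{Overview}

From now on we work with $q=-u/6$, which solves $q_t+q_{xxx}=6qq_x$, and we keep the names $\phi,f,g_1,g_2$ for its data. We put $\sigma=s+1$. Except in \S\ref{S:end}, $0\le\sigma<\frac12$.

\subsection{The Gardner equation}
For $\kappa\ne0$ let
$$\M_\kappa\rho=\rho_x+2\kappa\rho+\rho^2,\qquad G=G_\kappa(\rho)=6\kappa\rho^2+2\rho^3.$$
If $q=\M_\kappa\rho$, then \cite{MGK68}
\begin{equation}\label{E:miura}
q_t+q_{xxx}-6qq_x=(\partial_x+2\kappa+2\rho)(\rho_t+\rho_{xxx}-G_x).
\end{equation}
Thus $\M_\kappa$ maps solutions of the Gardner equation
\begin{equation}\label{E:gardner}
\rho_t+\rho_{xxx}=G_x
\end{equation}
to solutions of KdV. Write $(Y_0,Y_1,Y_2)=(\rho,\rho_x,\rho_{xx}-G)$. Substitution of $\rho_x=q-2\kappa\rho-\rho^2$ gives
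\begin{align}
Y_1+2\kappa Y_0&=q-\rho^2,\label{E:I1}\\
Y_2&=q_x-2(\kappa+\rho)q+4\kappa^2\rho,\label{E:I2}\\
\partial_xY_2+2\kappa Y_2&=q_{xx}-2q^2-2\rho q_x+2\rho^2q-4\kappa^2\rho^2.\label{E:I3}
\end{align}
The first two identities turn the boundary conditions for $q$ into nonlinear boundary conditions for $\rho$. Solutions of \eqref{E:gardner} satisfy $(\rho^2)_t+j_x=0$, where
\begin{equation}\label{E:flux}
j=2Y_0Y_2-Y_1^2+4\kappa\rho^3+\rho^4=2\rho q_x-q^2-2\rho^2q+4\kappa^2\rho^2.
\end{equation}
For a weight $\omega$ with $\omega'\in C_c^\infty(\Omega)$, this gives Kato's identity \cite{Kat83}
\begin{equation}\label{E:kato}
\frac d{dt}\int_\Omega\omega\rho^2+3\int_\Omega\omega'\rho_x^2=-[\omega j]_a^b+\int_\Omega\omega'''\rho^2-\int_\Omega\omega'(8\kappa\rho^3+3\rho^4).
\end{equation}

If $q(t)\in H^{-1}$, then $\rho(t)\in L^2$, and its time traces should lie in $H^{1/3}\subset L^6$. The cubic term $G$ is then in $L^2_t$ for each $x$, which is exactly what the linear estimate of \S\ref{S:est} requires. This controls differences of solutions in norms with an increasing exponential weight, and it settles the segment. On $\R^-$ we control the region $x\to-\infty$ by using \eqref{E:kato} for all large $\kappa$. On $\R^+$ we compare with the solution on the line. Global existence comes from a coercive estimate for the flux through the boundary.

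Several of these ideas have precedents. Miura-type maps are combined with Kato smoothing at $H^{-1}$ regularity in \cite{BK15}, and uniqueness for the Gardner equation on the line in a Kato class is proved in \cite{KKL23}. Weighted estimates for differences go back to \cite{KF84}. The use of a large spectral parameter to obtain equicontinuity is from \cite{KVZ18,KV19}. The Laplace transform is used as in \cite{BSZ06}, and the energy in \S\ref{S:global} is in the spirit of the symmetrizers of \cite{Kre70}. The mechanism behind Theorem \ref{T:ill} is that of \cite{Mol11}.

\subsection{Reduction to a statement about regular solutions}
We quote the following results.
\begin{itemize}
\item[(F)] For test data, \eqref{E:ibvp} has a regular solution on every $[0,T]$ \cite{Fam04,Fam07}.
\item[(KV)] KdV is globally well-posed in $H^3(\R)$ \cite{BS75}, and the flow extends to a continuous map $\R\times H^{-1}(\R)\to H^{-1}(\R)$ \cite[Theorem 1.1]{KV19}.
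\item[(H)] For $-\frac34<s<\frac12$, \eqref{E:ibvp} has a mild solution in $Z^s_T$, with $T$ depending only on the norm of the data. It is constructed by contraction, and so is a Lipschitz function of the data on bounded sets \cite[Theorem 1.3 and \S\S6--8]{Hol06}.
\end{itemize}
We use (H) only in \S\ref{S:end}. In \S\S\ref{S:left}--\ref{S:segment} we prove the following.

\begin{proposition}\label{P:cauchy}
Let $-1\le s<-\frac12$ and $b-a\ge10$. There are $T_1,\eps_1>0$, depending only on $s$, with the following property. Let $q_n$ be regular solutions on $[0,T]$, $T\le T_1$, whose data have norm at most $\eps_1$ in $\X^{-1}_T$ and are Cauchy in $\X^s_T$. Then $q_n$ is Cauchy in $Z^s_T$. On a segment, $\|q_n-q_m\|_{Z^s_T}$ is bounded by a constant times the distance between the data.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:local}]
For $\lambda\le1$, the scaling $q\mapsto\lambda^2q(\lambda x,\lambda^3t)$ dilates $\Omega$ by $\lambda^{-1}$. It multiplies the $\X^{-1}$ norm of the data by at most $\lambda^{1/2}$, if time norms are defined through extension by zero. So Proposition \ref{P:cauchy} applies to data of any size, on a time interval depending on that size. With (F) and the density of test data, it gives existence and continuous dependence. The equation passes to the limit because $q_n$ converges in $L^2_{\rm loc}$.

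Applying the proposition on consecutive time intervals, we also obtain:
\begin{itemize}
\item[$(*)$] For any $T$, regular solutions that are bounded in $C([0,T];H^{-1})$ and have Cauchy data in $\X^s_T$ are Cauchy in $Z^s_T$.
\end{itemize}
Uniqueness of mild solutions, for any $s\geq-1$, follows by interlacing two approximating sequences and using $(*)$ with $s=-1$.
\end{proof}

\section{Notation and function spaces}

The space $H^r(\Omega)$ consists of restrictions of elements of $H^r(\R)$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. We fix a linear extension operator $\phi\mapsto\phi^e$, given by reflection and cutoff. It is bounded from $H^r(\Omega)$ to $H^r(\R)$ for $-1\le r\le3$, uniformly in $b-a\ge10$.

For $|\alpha|<\frac12$, multiplication by the indicator of an interval is bounded on $H^\alpha(\R)$, uniformly in the interval \cite[Lemma 3.5]{JK95}. With $I=(0,T)$, we therefore norm $H^\alpha(I)$ by
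$$|h|_\alpha=\|1_Ih\|_{H^\alpha(\R)}.$$
The standard product rule $H^{\alpha}\cdot H^{\beta}\subset H^{\alpha+\beta-1/2}$, valid for $\alpha,\beta<\frac12$ and $\alpha+\beta>0$, gives
\begin{equation}\label{E:prod}
\begin{gathered}
|hk|_{1/6}\lesssim|h|_{1/3}|k|_{1/3},\qquad |hk|_{-1/6}\lesssim|h|_{1/3}|k|_0,\\
|hk|_{\sigma/3}\lesssim|h|_{1/6}|k|_{(1+\sigma)/3}.
\end{gathered}
\end{equation}
Note that $(\sigma-1)/3<-\frac16$, and that $L^1\subset H^{\sigma-1}$. The inequalities of H\"older and Sobolev, with interpolation, give
\begin{equation}\label{E:short}
|h|_{\sigma/3}\lesssim T^{1/3}|h|_{(1+\sigma)/3}.
\end{equation}
Finally, for $\theta\in C_c^\infty(\R)$ and all real $r$, we have (\cite{KPV91}, \cite[Lemma 5.5]{Hol06})
\begin{equation}\label{E:kpv}
\sup_x\|\theta(t)e^{-t\partial_x^3}\psi(x)\|_{H_t^{(r+1)/3}}\lesssim\|\psi\|_{H^r}.
\end{equation}

\section{Inverting the Gardner transform}

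Let $|\kappa|\ge1$ and $\Rs_\kappa=(\partial_x+2\kappa)^{-1}$. The kernel of $\Rs_\kappa$ is supported on one side of the origin. Hence $\Rs_\kappa$ acts on distributions on $\R^-$ if $\kappa>0$, and on $\R^+$ if $\kappa<0$. We call these two pairs $(\Omega,\kappa)$, and also $(\R,\kappa)$, \emph{admissible}. For admissible pairs,
$$\|\Rs_\kappa\|_{H^{r-1}\to H^r}\le1,\quad \|\Rs_\kappa\|_{L^2\to L^2}\le\tfrac12|\kappa|^{-1},\quad \|\Rs_\kappa\|_{L^1\to L^2}\le\tfrac12|\kappa|^{-1/2}.$$

\begin{lemma}\label{L:inv}
Let $(\Omega,\kappa)$ be admissible and $\|q\|_{H^{-1}}<\frac1{10}$. There is a unique $\rho=\M_\kappa^{-1}q$ with $\|\rho\|\le\frac15$ and $\M_\kappa\rho=q$, and $\|\rho\|\le2\|q\|_{H^{-1}}$. The map $\M_\kappa^{-1}$ is Lipschitz from $H^{\sigma-1}$ to $H^\sigma$ and commutes with restriction to the admissible half-line. If $q$ is a regular solution that stays in this ball, then $\rho\in C_tH^4\cap C^1_tH^1$ solves \eqref{E:gardner}.
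\end{lemma}

\begin{proof}
The map $\rho\mapsto\Rs_\kappa(q-\rho^2)$ is a contraction on $\{\|\rho\|\le\frac15\}$. Its fixed point depends smoothly on $q$. The Lipschitz bound and the regularity follow from the fixed point equation. By \eqref{E:miura}, $W=\rho_t+\rho_{xxx}-G_x$ satisfies $W=-2\Rs_\kappa(\rho W)$. Hence $\|W\|\le\|\rho\|\|W\|$, and $W=0$.
\end{proof}

We call $\rho$ the \emph{lift} of $q$. Unless stated otherwise, $\kappa=1$ on $\R^-$ and $\kappa=-1$ on $\R^+$.

On a segment we take $\kappa=-1$ and define the lift as follows. Put $\rho(\cdot,0)=(\M_{-1}^{-1}\phi^e)|_\Omega$. By \eqref{E:I2} and \eqref{E:I3}, the condition $\rho_t+\partial_xY_2=0$ at $x=b$ is an ordinary differential equation for $\rho(b,t)$, with continuous coefficients. Solve it, and then solve $\M_{-1}\rho=q$ in $x$. For a short time this gives $\rho\in C_tH^4\cap C_t^1H^1$. Since $W(b,t)=0$, \eqref{E:miura} gives $W\equiv0$. The construction continues as long as $\|\rho(t)\|$ is bounded, because then $\rho_x=q+2\rho-\rho^2$ is bounded in $L^1$.

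\section{Estimates}\label{S:est}

In this section $b-a\ge10$, the case $\Omega=\R$ is allowed, and $T\le1$.

\subsection{Linear estimates}
Let $v\in C_tH^3\cap C^1_tL^2$, $G\in C_tH^1$ and $F\in C_tL^2$ satisfy
\begin{equation}\label{E:lin}
v_t+v_{xxx}=G_x+F\quad\text{in }\Omega\times I.
\end{equation}
Set
$$N_\sigma(v;x)=|v(x)|_{(1+\sigma)/3}+|v_x(x)|_{\sigma/3}+|(v_{xx}-G)(x)|_{(\sigma-1)/3},$$
where $v(x)=v(x,\cdot)$. If $F=0$ and $\chi=\chi(x)$, then
\begin{equation}\label{E:cut}
(\chi v)_t+(\chi v)_{xxx}=(\chi G+3\chi'v_x)_x+\chi'''v-\chi'G.
\end{equation}

\begin{lemma}[Time traces]\label{L:time}
Let $\mathcal K(x)=\min(1,e^{-3x})$. Then, uniformly in $\Omega$, $T$, $x\in\overline\Omega$ and $\kappa\le0$,
\begin{align*}
N_\sigma(v;x)\lesssim{}&\|v(\cdot,0)\|_{H^\sigma}+\int_\Omega\mathcal K(x-y)\big(|G(y)|_{\sigma/3}+|F(y)|_{(\sigma-1)/3}\big)dy\\
&+e^{-3(x-a)}|(v_x+2\kappa v)(a)|_{\sigma/3}\\
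&+|v_x(b)|_{\sigma/3}+|(v_{xx}-G)(b)|_{(\sigma-1)/3}.
\end{align*}
\end{lemma}

\begin{proof}
For $\re z\ge64$ put $\tilde h=\int_0^Te^{-zt}h\,dt$. The roots of $\mu^3=-z$ are $\mu_0=-z^{1/3}$ and $\mu_\pm=e^{\pm i\pi/3}z^{1/3}$. They satisfy $\re\mu_0\le-3$ and $\re\mu_\pm\gtrsim|z|^{-2/3}$. For $i\in\{0,+,-\}$ let $A_i=\mu_i^2\tilde v+\mu_i\tilde v_x+(\tilde v_{xx}-\tilde G)$. Then
$$3\tilde v=\sum\mu_i^{-2}A_i,\qquad3\tilde v_x=\sum\mu_i^{-1}A_i,\qquad3(\tilde v_{xx}-\tilde G)=\sum A_i,$$
and \eqref{E:lin} becomes
$$\partial_xA_i=\mu_iA_i+S_i,\qquad S_i=\mu_i\tilde G+\tilde F+v(\cdot,0)-e^{-zT}v(\cdot,T).$$
Since the $A_i$ are bounded in $x$,
\begin{align*}
A_0(x)&=e^{\mu_0(x-a)}A_0(a)+U_0(x),&U_0(x)&=\int_a^xe^{\mu_0(x-y)}S_0\,dy,\\
A_\pm(x)&=e^{\mu_\pm(x-b)}A_\pm(b)+U_\pm(x),&U_\pm(x)&=-\int_x^be^{\mu_\pm(x-y)}S_\pm\,dy.
\end{align*}
At the endpoints,
$$A_0(a)=\beta_a-\sum_\pm\frac{\mu_0^2(\mu_\pm+2\kappa)}{\mu_\pm^2(\mu_0+2\kappa)}A_\pm(a),\qquad A_\pm(b)=\beta_\pm+\frac{\mu_\pm^2}{\mu_0^2}A_0(b).$$
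Here $\beta_a=3\mu_0^2(\mu_0+2\kappa)^{-1}(\tilde v_x+2\kappa\tilde v)(a)$, and $\beta_\pm$ are holomorphic bounded combinations of $z^{1/3}\tilde v_x(b)$ and $(\tilde v_{xx}-\tilde G)(b)$. Because $\kappa\le0$, the number $|\mu_0+2\kappa|$ is at least $|\mu_0|$ and at least $|\mu_\pm+2\kappa|$. So the coefficients of $A_\pm(a)$ and $A_0(b)$ have modulus at most $1$.

As $2e^{-3(b-a)}<\frac12$, we can solve for $A_0(a)$ and $A_\pm(b)$. We find that each $A_i(x)$ is a combination, with uniformly bounded holomorphic coefficients, of
\begin{equation}\label{E:terms}
U_0(x),\ U_\pm(x),\ U_0(b),\ \beta_\pm,\ e^{-3(x-a)}U_\pm(a),\ e^{-3(x-a)}\beta_a.
\end{equation}

The contribution of $v(\cdot,T)$ is $e^{-zT}$ times a holomorphic function of polynomial growth. By the Paley--Wiener theorem its inverse transform vanishes for $t<T$, so we may discard it. By Plancherel's theorem, it remains to bound the other contributions to \eqref{E:terms} in $L^2(|z|^{2(\sigma-1)/3}d\tau)$ on the line $z=64+i\tau$.

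Every integral in \eqref{E:terms}, with its prefactor, has kernel at most $\mathcal K(x-y)$. So Minkowski's inequality handles $G$ and $F$. The $\beta$'s give the boundary terms. The contribution of $v(\cdot,0)$ to $U_i(p)$ is the quantity $A_i(p)$ formed from the solution $e^{-t\partial_x^3}(1_\Omega v(\cdot,0))$ on $\R\times(0,\infty)$. It is bounded by \eqref{E:kpv}, applied to this solution and its first two derivatives on unit time intervals.
\end{proof}

\begin{lemma}[Space traces]\label{L:space}
If $F=0$ and $J\subset\Omega$ is an interval, then
$$\sup_t\|v(\cdot,t)\|_{H^\sigma(J)}\lesssim\|v(\cdot,0)\|_{H^\sigma}+\sum_{x\in\partial J}N_\sigma(v;x)+\int_J|G(y)|_{\sigma/3}\,dy.$$
\end{lemma}

\begin{proof}
Let $\zeta$ solve $\zeta_t+\zeta_{xxx}=0$ on the line, with Schwartz value $\psi$ at time $t_0\le T$. Then
$$\frac d{dt}\int_Jv\zeta=-\big[(v_{xx}-G)\zeta-v_x\zeta_x+v\zeta_{xx}\big]_{\partial J}-\int_JG\zeta_x.$$
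By \eqref{E:kpv}, $|\partial_x^i\zeta(x)|_{(1-\sigma-i)/3}\lesssim\|\psi\|_{H^{-\sigma}}$ for $i=0,1,2$. Integrate over $(0,t_0)$ and use duality.
\end{proof}

\begin{lemma}[Exchange of space and time regularity]\label{L:exch}
Let $F=0$, let $\chi\in C_c^\infty(\Omega)$ be supported in a compact interval $J$, and let $\Lambda=\la\xi\ra+\la\tau\ra^{1/3}$. The space-time Fourier transform $V$ of $1_I\chi v$ satisfies
\begin{align*}
\|\Lambda^{1+\sigma}V\|_{L^2}\lesssim{}&\min\big(\|\chi v\|_{L^2_tH^{1+\sigma}_x},\|\chi v\|_{L^2_xH_t^{(1+\sigma)/3}}\big)\\
&+\|v\|_{L^\infty_tL^2(J)}+\|v_x\|_{L^2(J\times I)}+\|G\|_{L^2(J\times I)}.
\end{align*}
\end{lemma}

\begin{proof}
Where $\la\tau\ra$ and $\la\xi\ra^3$ are within a factor $100$ of each other, either norm in the minimum suffices. Elsewhere $|\tau-\xi^3|\gtrsim\Lambda^3$. Apply $\partial_t+\partial_x^3$ to $1_I\chi v$. The result is the right side of \eqref{E:cut}, which lies in $L^2_tH^{-1}_x$, plus $\chi v$ times point masses at $t=0,T$. Now use $\Lambda^{\sigma-2}\le\la\xi\ra^{-1}$ and $\sup_\xi\int\Lambda^{2\sigma-4}d\tau<\infty$.
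\end{proof}

\subsection{An a priori estimate}

\begin{proposition}\label{P:apriori}
Let $\kappa=\pm1$, with $\kappa=-1$ if $a$ is finite. If $\Omega=\R^+$, any $\kappa\le-1$ is allowed. There are absolute constants $T_0,\eps_0,C$ such that the following holds. Let $\rho\in C_tH^4\cap C_t^1H^1$ solve \eqref{E:gardner} on $[0,T]$, $T\le T_0$, and let $f,g_1,g_2$ be the boundary data of $\M_\kappa\rho$. If
$$\eps:=\|\rho(\cdot,0)\|+|f|_0+|g_1|_0+|g_2|_{-1/3}\le\eps_0/|\kappa|,$$
then
$$\mathcal A:=\sup_t\|\rho(\cdot,t)\|+\sup_xN_0(\rho;x)\le C\eps.$$
\end{proposition}

\begin{proof}
The quantity $\mathcal A$ is continuous in $T$ and tends to $\|\rho(\cdot,0)\|$ as $T\to0$. So it suffices to prove, assuming $|\kappa|\mathcal A\le1$, that
$$\mathcal A\lesssim\beta:=\eps+\big(T^{1/3}+(|\kappa|\mathcal A)^{1/2}\big)\mathcal A.$$
By \eqref{E:prod} and \eqref{E:short}, for every $x$,
$$|\rho(x)|_0+|G(x)|_0\lesssim\beta,\qquad\int_I(|\kappa||\rho|^3+\rho^4)\,dt\lesssim\beta^2.$$
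By \eqref{E:I1} and \eqref{E:I2}, the boundary terms in Lemma \ref{L:time} are $O(\beta)$; recall that $|\kappa|=1$ when $b$ is finite. By \eqref{E:flux},
\begin{equation}\label{E:jb}
\Big|\int_0^tj(x,t')\,dt'\Big|\lesssim N_0(\rho;x)^2+\beta^2.
\end{equation}

\emph{Step 1.} If $b<\infty$, Lemma \ref{L:time} gives $N_0(\rho;b)\lesssim\beta$, because $\mathcal K(b-y)$ is integrable over $\Omega$.

\emph{Step 2.} Let $J$ be a unit interval at distance at least $1$ from $\partial\Omega$. Use \eqref{E:kato} with a nondecreasing $\omega$ that vanishes near $a$, has $\omega'\ge1$ on $J$, and has $\omega'=0$ at distance more than $\frac12$ from $J$. Step 1 and \eqref{E:jb} give $\|\rho_x\|_{L^2(J\times I)}\lesssim\beta$.

\emph{Step 3.} Given $x\in\overline\Omega$, take $\chi=1$ near $x$, supported in $[x-5,x+5]$, with $\chi'=0$ within distance $1$ of $\partial\Omega$. Lemma \ref{L:time} applied to \eqref{E:cut}, together with Step 2, gives $N_0(\rho;x)\lesssim\beta$.

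\emph{Step 4.} By \eqref{E:kato} with $\omega=1$, \eqref{E:jb} and Step 3, $\|\rho(\cdot,t)\|\lesssim\beta$.
\end{proof}

Consequently, a regular solution whose data have small norm $\eps$ in $\X_T^{-1}$, with $T\le T_0$, has a lift on all of $[0,T]$, and
\begin{equation}\label{E:qb}
\sup_t\|q(\cdot,t)\|_{H^{-1}}+\sup_x|q(x)|_0\lesssim\eps.
\end{equation}
If $\rho,\rho'$ are two such lifts, then $w=\rho-\rho'$ solves \eqref{E:lin} with $F=0$ and $G=Pw$, where $P=6\kappa(\rho+\rho')+2(\rho^2+\rho\rho'+\rho'^2)$. By \eqref{E:prod},
\begin{equation}\label{E:P}
|(Pw)(x)|_{\sigma/3}+|((\rho+\rho')w)(x)|_{\sigma/3}\lesssim\eps|w(x)|_{(1+\sigma)/3}.
\end{equation}
By \eqref{E:I1}, \eqref{E:I2} and \eqref{E:prod}, the corresponding solutions of KdV satisfy
\begin{equation}\label{E:back}
\begin{gathered}
|(q-q')(x)|_{\sigma/3}+|(q-q')_x(x)|_{(\sigma-1)/3}\lesssim N_\sigma(w;x),\\
\|(q-q')(\cdot,t)\|_{H^s}\lesssim\|w(\cdot,t)\|_{H^\sigma}.
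\end{gathered}
\end{equation}

\subsection{High frequency estimates}
For $k\ge1$ let $S_k=\Rs_k(\partial_x+2)$. Its symbol has size $\min(1,\la\xi\ra/k)$. For $K\ge1$ define
$$\|h\|_{(K)}^2=\sum_kk^{2\sigma}\|S_kh\|_{L^2(\R)}^2,$$
where $k$ runs over $K,2K,4K,\dots$ if $\sigma>0$, and takes only the value $K$ if $\sigma=0$. This is comparable to $\int\la\xi\ra^{2\sigma}\min(1,\la\xi\ra/K)^{2-2\sigma}|\hat h|^2d\xi$. Hence
\begin{equation}\label{E:tail}
\|h\|_{H^\sigma}\le C\|h\|_{(K)}+C_K\|h\|_{H^{-1}}.
\end{equation}
Also, $\|h\|_{(K)}\to0$ as $K\to\infty$, uniformly on precompact subsets of $H^\sigma$, and likewise in $L^2(I;H^\sigma)$.

\begin{lemma}\label{L:high}
Let $\Omega=\R^-$ or $\R$. Let $q$ be a regular solution satisfying \eqref{E:qb} with $\eps$ small, and put $\rho^k=\M_k^{-1}q$, $\rho=\rho^1$. Let $\chi$ be smooth and supported in $\Omega$, with $\chi,\chi'$ bounded, and let $J\subset\Omega$ be a compact interval. With constants depending only on $\chi$ and $|J|$:
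\begin{enumerate}
\item[(a)] At each time, $\|\chi\rho^k-S_k(\chi\rho)\|_{L^2(\R)}+\|\rho^k-S_k(1_\Omega\rho)\|\lesssim k^{-1/2}$.
\item[(b)] $\iint_{J\times I}\big((\rho^k)^2+(\rho^k)^4\big)\lesssim k^{-1}$, and
$$k\iint_{J\times I}|\rho^k|^3\lesssim k^{-1/2}\|\rho^k\|_{L^\infty_tL^2(J)}.$$
\item[(c)] If $\chi$ has compact support, $\|\chi\rho^k_x-S_k(\chi q)\|_{L^2(\R\times I)}\lesssim k^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $\M_k\rho^k=\M_1\rho$ we get
$$\chi\rho^k-S_k(\chi\rho)=\Rs_k\big(\chi(\rho^2-(\rho^k)^2)+\chi'(\rho^k-\rho)\big).$$
This, and the same identity on $\Omega$ without $\chi$, prove (a).

Next integrate $\rho^k_x+(2k+\rho^k)\rho^k=q$ from $-\infty$. Since $|\int_y^x\rho^k|\le1+k|x-y|$,
$$|\rho^k(x,t)|\lesssim\int_{-\infty}^xe^{-k(x-y)}|q(y,t)|\,dy.$$
By \eqref{E:qb} and the inequalities of Minkowski and Cauchy--Schwarz,
$$\sup_x|\rho^k(x)|_0\lesssim k^{-1},\qquad\|\rho^k\|_{L^2_tL^\infty(J)}\lesssim k^{-1/2}.$$
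H\"older's inequality now gives (b). For (c), write
$$(\chi\rho^k)_x=(S_k-2\Rs_k)(\chi q)+\partial_x\Rs_k\big(\chi'\rho^k-\chi(\rho^k)^2\big),$$
and use (b) and $\|\partial_x\Rs_k\|_{L^2\to L^2}\le1$.
\end{proof}

If $\rho$ is bounded in $L^\infty_tH^\sigma$ near $J$, then (a) gives $\|\rho^k\|_{L^\infty_tL^2(J)}\lesssim k^{-\sigma}$. In that case, for $\omega'$ supported in $J$, the last two integrals in \eqref{E:kato} for $\rho^k$ contribute
\begin{equation}\label{E:err}
O(k^{-1/2-\sigma})
\end{equation}
after integration in time. Multiplied by $k^{2\sigma}$ and summed as above, such errors give $O(K^{\sigma-1/2})$.

\section{The left half-line problem}\label{S:left}

We prove Proposition \ref{P:cauchy} for $\Omega=\R^-$. Let $\rho_n$ be the lift of $q_n$, let $w=\rho_n-\rho_m$, and let $\Delta_{nm}$ be the distance between the data in $\X^s_T$.

\emph{Step 1: time traces.} This step uses only $b<\infty$. Put $W=\sup_xe^{x-b}N_\sigma(w;x)$, which is finite. By \eqref{E:I1} and \eqref{E:I2},
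\begin{align*}
w_x+2\kappa w&=(q_n-q_m)-(\rho_n+\rho_m)w,\\
w_{xx}-Pw&=(q_n-q_m)_x-2(\kappa+\rho_n)(q_n-q_m)-2wq_m+4w.
\end{align*}
We insert these at the endpoints in Lemma \ref{L:time}, and use $e^{x-y}\mathcal K(x-y)\le e^{-|x-y|}$. By \eqref{E:prod}, \eqref{E:short}, \eqref{E:P} and Lemma \ref{L:inv},
$$W\lesssim\Delta_{nm}+(\eps_1+T^{1/3})W.$$
For small $\eps_1$ and $T_1$ it follows that
\begin{equation}\label{E:W}
\sup_xe^{x-b}N_\sigma(\rho_n-\rho_m;x)\lesssim\Delta_{nm}.
\end{equation}
By \eqref{E:back}, it remains to show that $\rho_n$ is Cauchy in $C_tH^\sigma(\R^-)$.

\emph{Step 2: bounded regions.} By \eqref{E:W} and Lemma \ref{L:space}, $\rho_n$ is Cauchy in $C_tH^\sigma(J)$ for bounded $J\subset\R^-$. By Lemma \ref{L:exch}, $\chi\rho_n$ is Cauchy in $L^2_tH^{1+\sigma}$ for $\chi\in C_c^\infty(\R^-)$. Since $H^1\cdot H^\sigma\subset H^\sigma$, the sequence $\chi q_n$ is Cauchy in $L^2_tH^\sigma$.

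\emph{Step 3: high frequencies.} Let $\chi_1$ be smooth and nonincreasing, equal to $1$ for $x\le-2$ and $0$ for $x\ge-1$. Let $\chi\in C_c^\infty(\R^-)$ equal $1$ on $[-2,-1]$. Apply \eqref{E:kato} to $\rho_n^k=\M_k^{-1}q_n$ with $\omega=\chi_1^2$. By \eqref{E:err},
$$\|\chi_1\rho_n^k(t)\|^2\lesssim\|\rho_n^k(0)\|^2+\|\chi\partial_x\rho_n^k\|_{L^2(\R\times I)}^2+k^{-1/2-\sigma}.$$
Multiply by $k^{2\sigma}$, sum, and use Lemma \ref{L:high}:
\begin{multline}\label{E:equi}
\|\chi_1\rho_n(t)\|_{(K)}^2+\|\chi_1\rho_n^K(t)\|^2\\
\lesssim\|1_\Omega\rho_n(0)\|_{(K)}^2+\int_I\|\chi q_n\|_{(K)}^2dt+K^{\sigma-1/2}.
\end{multline}
Cauchy sequences are precompact, so the right side tends to $0$ as $K\to\infty$, uniformly in $n$.

\emph{Step 4: the region $x\to-\infty$.} For $R\geq2$ let $\omega_R=\chi_1(x/R)^2$ and $d\mathfrak m=|\omega_R'|\,dx\,dt$. Fix $k$. By \eqref{E:qb} and Lemma \ref{L:high}(b), the function $\partial_x\rho_n^k=q_n-2k\rho_n^k-(\rho_n^k)^2$ is bounded in $L^2(J\times I)$, uniformly in $n$ and in unit intervals $J$. We have the embedding
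\begin{equation}\label{E:L6}
L^\infty_tL^2(J)\cap L^2_tH^1(J)\subset L^6(J\times I).
\end{equation}
Therefore $\|\rho^k_n\|_{L^6(\mathfrak m)}+\|q_n\|_{L^2(\mathfrak m)}\le C_k$, while $\|\rho_n^k\|_{L^2(\mathfrak m)}\lesssim R^{-1/2}$. So, as $R\to\infty$, $\rho_n^k\to0$ in $L^p(\mathfrak m)$ for $2\le p\le4$, and $\partial_x\rho_n^k-q_n\to0$ in $L^2(\mathfrak m)$. Thus \eqref{E:kato} gives, uniformly in $n$ and $t$,
$$\int\omega_R\rho_n^k(t)^2=\int\omega_R\rho_n^k(0)^2+3\int_0^t\!\!\int|\omega_R'|q_n^2+o(1).$$
The double integral does not depend on $k$. Comparing $k=1$ with $k=K$, we obtain
$$\int\omega_R\rho_n(t)^2\le\int\omega_R\rho_n(0)^2+\|\chi_1\rho_n^K(t)\|^2+o(1).$$
Choose $K$ large by \eqref{E:equi}, and then $R$ large. The left side is then uniformly small. With Step 2, this shows that $\rho_n$ is Cauchy in $C_tL^2(\R^-)$. By \eqref{E:tail}, \eqref{E:equi} and Step 2, it is Cauchy in $C_tH^\sigma(\R^-)$. \qed

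\section{The right half-line problem}\label{S:right}

Now let $\Omega=\R^+$. Let $p_n$ be the solution of KdV on the line with initial value $\phi_n^e$, and let $r_n=\M_{-1}^{-1}p_n$. Proposition \ref{P:apriori} applies to $r_n$.

\emph{Step 1: the solutions on the line.} Put $r_n^k=\M_k^{-1}p_n$ for $k\ge1$. Its $L^2(\R)$ norm is conserved, so Lemma \ref{L:high}(a) gives
$$\|r_n^1(t)\|_{(K)}^2\lesssim\|r_n^1(0)\|_{(K)}^2+K^{2\sigma-1}.$$
By (KV), $r^1_n$ is Cauchy in $C_tL^2$. By \eqref{E:tail} it is then Cauchy in $C_tH^\sigma$. Hence $p_n$ is Cauchy in $C_tH^s(\R)$, and $r_n$ is Cauchy in $C_tH^\sigma(\R)$.

Let $\chi\in C_c^\infty(\R)$, and apply \eqref{E:kato} to $r_n^k$ with $\omega'=\chi^2$. By \eqref{E:err} and Lemma \ref{L:high},
$$\int_I\|\chi p_n\|_{(K)}^2dt\lesssim\|r_n^1(0)\|_{(K)}^2+K^{\sigma-1/2}.$$
By \eqref{E:tail}, $\chi p_n$ is Cauchy in $L^2_tH^\sigma$. We have $\partial_xr_n=p_n+2r_n-r_n^2$, and $r_n$ is bounded in $L^2_tH^1_{\rm loc}$. So $\chi r_n$ is Cauchy in $L^2_tH^{1+\sigma}$.

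By \eqref{E:L6}, $G_{-1}(r_n)$ is Cauchy in $L^2(J\times I)$ for bounded $J$. Lemma \ref{L:exch} now shows that $w=r_n-r_m$ satisfies
$$\int_J\big(|w(x)|_{(1+\sigma)/3}^2+|w_x(x)|_{\sigma/3}^2\big)dx\to0.$$
Apply Lemma \ref{L:time} on $\R$ to $\chi w$, using \eqref{E:cut} and \eqref{E:P}. This gives
\begin{equation}\label{E:line}
N_\sigma(r_n-r_m;x)\to0\quad\text{locally uniformly in }x.
\end{equation}
In particular $p_n(0,\cdot)$ is Cauchy in $H^{\sigma/3}(I)$, by \eqref{E:back}.

\emph{Step 2: the correction decays.} Let $\rho_n$ be the lift of $q_n$, and put $d_n=\rho_n-r_n$ on $\R^+$. By Lemma \ref{L:inv}, $d_n(\cdot,0)=0$. Moreover,
\begin{align*}
\partial_td_n+\partial_x^3d_n&=\partial_x(P_nd_n),\\
(\partial_x-2)d_n&=f_n-p_n-(2r_n+d_n)d_n\quad\text{at }x=0,
\end{align*}
where $P_n$ is as in \eqref{E:P}.

For fixed $n$, the functions $P_n$, $\partial_xP_n$, $\partial_td_n$ and the boundary values of $d_n,\partial_xd_n,\partial_x^2d_n$ are bounded. Apply Gronwall's inequality to $\int\omega d_n^2$ with $\omega=e^{20x}/(1+\eta e^{20x})$, and let $\eta\downarrow0$. This gives $e^{10x}d_n\in L^\infty_tL^2$. Interpolating with the bounds on $\partial_xd_n$ and $\partial_td_n$, we get $|d_n(x)|_{(1+\sigma)/3}\le C_ne^{-5x/2}$.

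Since $e^{2(x-y)}\mathcal K(x-y)\le e^{-|x-y|}$, we may now absorb the nonlinear terms in Lemma \ref{L:time} by \eqref{E:P}. We obtain, uniformly in $n$,
\begin{equation}\label{E:dn}
\sup_xe^{2x}N_\sigma(d_n;x)\lesssim|f_n-p_n(0,\cdot)|_{\sigma/3}\le C.
\end{equation}

\emph{Step 3: convergence of the correction.} Let $w=d_n-d_m$. It solves \eqref{E:lin} with $F=0$ and
\begin{align*}
G={}&G_{-1}(r_n+d_n)-G_{-1}(r_n+d_m)\\
&+6d_m(r_n-r_m)(r_n+r_m+d_m-2).
\end{align*}
By \eqref{E:prod} and \eqref{E:dn},
$$|G(x)|_{\sigma/3}\lesssim\eps_1|w(x)|_{(1+\sigma)/3}+e^{-2x}|(r_n-r_m)(x)|_{1/3}.$$
The nonlinear term in the boundary condition for $w$ is $-(2r_n+d_n+d_m)w-2(r_n-r_m)d_m$, and it obeys the same bound. Lemma \ref{L:time} gives
\begin{align*}
\sup_xe^xN_\sigma(w;x)\lesssim{}&|f_n-f_m|_{\sigma/3}+|(p_n-p_m)(0,\cdot)|_{\sigma/3}\\
&+\sup_{x\ge0}e^{-x}|(r_n-r_m)(x)|_{1/3}.
\end{align*}
The right side tends to $0$, by \eqref{E:line} and the uniform bound on $N_0(r_n;x)$. By Lemma \ref{L:space} with $J=\R^+$, $d_n$ is also Cauchy in $C_tH^\sigma(\R^+)$. Since $\rho_n=r_n+d_n$, Step 1 and \eqref{E:back} complete the proof. \qed

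\section{The line segment problem}\label{S:segment}

Estimate \eqref{E:W} holds on a segment, with $\eps_1$ and $T_1$ independent of its length. The weight $e^{x-b}$ is now bounded below. Lemma \ref{L:space} with $J=\Omega$, together with \eqref{E:P} and \eqref{E:back}, gives
$$\|q_n-q_m\|_{Z^s_T}\le C(s,b-a)\Delta_{nm}.$$
This finishes the proof of Proposition \ref{P:cauchy}. \qed

\section{Global existence on the half-lines}\label{S:global}

The main point is that small solutions stay small for a time longer than scaling requires.

\begin{proposition}\label{P:long}
There are $\eps_2,C_2>0$ with the following property. Let $q$ be a regular solution on $\R^\pm\times[0,T]$ whose data have norm at most $\eps\le\eps_2$ in $\X^{-1}_T$, and let $T\le\eps^{-7}$. Then its lift exists on $[0,T]$, and $\|\rho(t)\|\le C_2\eps$.
\end{proposition}

Put $\delta=C_2\eps$. By continuity, it suffices to assume $\|\rho(t)\|\le\delta$ on $[0,T]$ and to prove $\|\rho(T)\|\le\delta/2$. We use a parameter $M\ge1$, with $M=1$ on $\R^-$. We shall choose $M$, then $C_2$, then $\eps_2$. Implicit constants depend on none of these.

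\subsection{Preliminaries}
We first claim that
\begin{equation}\label{E:window}
\|\rho(t)\|\lesssim\|\rho(t_0)\|+\eps\quad\text{for }0\le t-t_0\le2M.
\end{equation}
On $\R^-$ this follows by iterating Proposition \ref{P:apriori}. On $\R^+$, the function $K\rho(Kx,t_0+K^3t)$ solves \eqref{E:gardner} with $\kappa=-K$. This scaling multiplies both $\|\rho\|$ and $\|f\|_{L^2}$ by $K^{1/2}$. Take $K^3T_0=2M$, and use that the constant in Proposition \ref{P:apriori} does not depend on $\kappa$. This proves \eqref{E:window}, and we may now assume $T>2M$.

By Proposition \ref{P:apriori}, $N_0(\rho;x)\lesssim\delta$ on each unit time interval in $[0,T]$. Extend $\rho$ by zero in time. A partition of unity and the product rule show that multiplication by $\rho(x,\cdot)$ has norm $O(\delta)$ as a map
\begin{equation}\label{E:mult}
H^\alpha(\R)\to H^{\alpha-1/6}(\R)\ \ (-\tfrac16\le\alpha\le\tfrac13),\qquad H^{-1/3}(\R)\to H^{-2/3}(\R).
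\end{equation}
The last bound is dual to $H^{1/3}\cdot H^{2/3}\subset H^{1/3}$.

Let $\theta\in C_c^\infty(0,T)$ increase to $1$ on $[0,M]$, equal $1$ on $[M,T-M]$, and decrease on $[T-M,T]$, with $|\theta'|\le2/M$. Then $\|\theta'\rho(x)\|_{L^2_t}\lesssim\delta M^{-1/2}$. For any $C^1$ function $E(t)$,
\begin{equation}\label{E:avg}
\inf_{[T-M,T]}E\le\sup_{[0,M]}E+\int\theta^2E'\,dt.
\end{equation}

Let $V(x,\tau)\in\mathbb C^3$ be the Fourier transform in time of $\theta\,(Y_0,Y_1,Y_2)$. It satisfies
\begin{equation}\label{E:ode}
\partial_xV=\A V+(0,\widehat{\theta G},\widehat{\theta'\rho}),\qquad\A V=(V_1,V_2,-i\tau V_0).
\end{equation}
Define
\begin{gather*}
|V|_\tau^2=\la\tau\ra^{2/3}|V_0|^2+|V_1|^2+\la\tau\ra^{-2/3}|V_2|^2,\\
\N(x)^2=\int|V(x,\tau)|_\tau^2d\tau,\qquad\N=\N(0).
\end{gather*}
The eigenvectors of $\A$ are $y_\mu=(1,\mu,\mu^2)$, where $\mu^3=-i\tau$. The eigenvalues have real parts $0$ and $\pm\frac{\sqrt3}2|\tau|^{1/3}$. Fix $\tau_0\in(0,1]$. For $|\tau|>\tau_0$, let $\mu$ be the eigenvalue for which $e^{\mu x}$ grows as $x$ moves into $\Omega$, and let
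$$\Pi V=\frac{\mu^2V_0+\mu V_1+V_2}{3\mu^2}\,y_\mu$$
be its spectral projection. For $|\tau|\le\tau_0$ put $\Pi=0$. The next lemma says that this mode is nearly absent at the boundary.

\begin{lemma}\label{L:grow}
If $\eps_2$ is small enough, then with a constant depending only on $\tau_0$,
$$\int|\Pi V(0,\tau)|_\tau^2\,d\tau\lesssim\delta\N^2+\delta^2/M.$$
\end{lemma}

\begin{proof}
The two cases are symmetric, so take $\Omega=\R^+$. Let $\nu=\frac{\sqrt3}2\tau_0^{1/3}$ and $\ell=\delta^{-1/2}$. For $x\ge0$, in the operator norm of $|\cdot|_\tau$,
$$\|e^{x\A}(1-\Pi)\|\lesssim e^{\nu x},\qquad\|e^{-x\A}\Pi\|\lesssim e^{-\nu x}.$$
For $|\tau|\ge\tau_0/8$ this holds because the spectral projections are uniformly bounded. For smaller $|\tau|$ it follows from Cauchy's formula on the circle of radius $\nu$.

By \eqref{E:mult}, the source in \eqref{E:ode} at the point $y$ has norm $O(\delta\N(y)+\delta M^{-1/2})$. Integrate $(1-\Pi)V$ forward from $0$, and $\Pi V$ backward from $\ell$. We get
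$$\sup_{0\le x\le\ell}e^{-\nu x}\N(x)\lesssim\N+\mathcal S,\qquad\int|\Pi V(0,\tau)|^2_\tau d\tau\lesssim\mathcal S^2,$$
where
$$\mathcal S=e^{-\nu\ell}\N(\ell)+\delta\int_0^\ell e^{-\nu y}\N(y)\,dy+\delta M^{-1/2}.$$
Summing over unit time intervals gives $\N(\ell)\lesssim\delta T^{1/2}$. Since $T\le\eps^{-7}$, we have $e^{-\nu\ell}T^{1/2}\le M^{-1/2}$ for small $\eps$. Hence $\mathcal S\lesssim\delta\ell(\N+\mathcal S)+\delta M^{-1/2}$. As $\delta\ell=\delta^{1/2}$, the lemma follows.
\end{proof}

\subsection{The left half-line}
Take $\tau_0=1$ and put $m=\rho(0,\cdot)$. At $x=0$,
$$Y_1=g_1-2m-m^2,\qquad Y_2=g_2-2(1+m)g_1+4m.$$
For $|\tau|>1$, the component $V_0$ is controlled by $\Pi V$, $V_1$ and $V_2$. So Lemma \ref{L:grow} and \eqref{E:mult} give $\N\lesssim\|\theta m\|_{L^2}+\delta^{1/2}\N+\delta$. Therefore $\N\lesssim\|\theta m\|_{L^2}+\delta$.

By \eqref{E:flux}, the function $E=\|\rho\|^2$ satisfies
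$$E'=g_1^2-2mg_2+2m^2g_1-4m^2.$$
Consequently
$$\int\theta^2E'\,dt\le-4\|\theta m\|_{L^2}^2+C\eps(\eps+\N)\le C\eps\delta.$$
Now \eqref{E:avg} and \eqref{E:window} give $\|\rho(T)\|^2\le C\eps\delta=C\delta^2/C_2$. This is at most $\delta^2/4$ if $C_2$ is large.

\subsection{The right half-line}
Here the flux of $\|\rho\|^2$ is indefinite at low frequencies, and we correct it with a second lift. Let $\rho_*=\M_{-2}^{-1}q$. It obeys the same local bounds as $\rho$, and we define $V_*$, $\N_*$, $j_*$ accordingly. Put
$$E=8\|\rho_*\|^2-\|\rho\|^2,\qquad\text{so that}\quad E'=(8j_*-j)|_{x=0}.$$
We have $\rho=(1-2\Rs_{-1})\rho_*+\Rs_{-1}(\rho_*^2-\rho^2)$, and a similar formula for $\rho_*$. These give $\|\rho\|\le(2+C\delta)\|\rho_*\|$ and $\|\rho_*\|\le2\|\rho\|$. Thus $E$ is comparable to $\|\rho\|^2$.

From now on everything is evaluated at $x=0$. Let $\Q(V)=2\re V_0\overline{V_2}-|V_1|^2$, so that $|\Q(V)|\lesssim|V|_\tau^2$. By \eqref{E:flux} and \eqref{E:mult},
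\begin{equation}\label{E:Eprime}
\int\theta^2E'\,dt=\frac1{2\pi}\int\big(8\Q(V_*)-\Q(V)\big)d\tau+O\big(\delta(\N^2+\N_*^2)\big).
\end{equation}

We next express $V_*$ through $V$. By \eqref{E:I1}--\eqref{E:I3} and $\partial_xY_2=-\rho_t$, the components of $(\A+2\kappa)V$ are the Fourier transforms of
\begin{gather*}
\theta(q-\rho^2),\qquad\theta(q_x-2\rho q-2\kappa\rho^2),\\
\theta(q_{xx}-2q^2-2\rho q_x+2\rho^2q-4\kappa^2\rho^2)-\theta'\rho.
\end{gather*}
In the difference $(\A-2)V-(\A-4)V_*$, all terms not containing $\rho$ or $\rho_*$ cancel. By \eqref{E:I2}, $\|\theta q_x\|_{H^{-1/3}}\lesssim\N+\eps$. So by \eqref{E:mult}, the difference has norm $O(\delta(\N+\N_*)+\delta M^{-1/2})$ in $L^2\times H^{-1/3}\times H^{-2/3}$.

The operator $(\A-4)^{-1}=-(\A^2+4\A+16)/(64+i\tau)$ has norm $O(\la\tau\ra^{-1/3})$ for $|\cdot|_\tau$. Hence $\B=(\A-4)^{-1}(\A-2)$ is uniformly bounded. After absorbing $\delta\N_*$, we obtain
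\begin{equation}\label{E:Vstar}
\Big(\int|V_*-\B V|_\tau^2d\tau\Big)^{1/2}\lesssim\delta\N+\delta M^{-1/2}.
\end{equation}

\begin{lemma}\label{L:form}
There are $\tau_0,c,C>0$ such that, for all $\tau\in\R$ and $V\in\mathbb C^3$,
$$8\Q(\B V)-\Q(V)\le-c|V|_\tau^2+C|V_1-2V_0|^2+C|\Pi V|_\tau^2.$$
\end{lemma}

\begin{proof}
First let $\tau=0$. If $(\A-2k)U=(0,z_1,z_2)$, then solving for $U$ gives
$$\Q(U)=\frac{|z_2|^2}{16k^4}-\frac{|z_1|^2}{4k^2}.$$
Suppose $V_1=2V_0$. Then $(\A-2)V=(\A-4)\B V$ has the form $(0,z_1,z_2)$, and
$$8\Q(\B V)-\Q(V)=-\tfrac14|z_1|^2-\tfrac1{32}|z_2|^2.$$
So the form is negative definite on $\{V_1=2V_0\}$. This proves the inequality at $\tau=0$ for large $C$. By continuity it holds for $|\tau|\le\tau_0$, if $\tau_0$ is small.

Now let $|\tau|>\tau_0$. Denote the imaginary eigenvalue by $i\xi$, and the eigenvalue with negative real part by $\mu$. Since $|\mu-2|\approx|y_\mu|_\tau$, the distance from $V$ to the line $\{\Pi V=0,\ V_1=2V_0\}$ is $O(|\Pi V|_\tau+|V_1-2V_0|)$. So it suffices to prove uniform negativity on this line. There
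$$V=\alpha y_{i\xi}+\alpha'y_\mu,\qquad|\alpha'|=|\alpha|\frac{|i\xi-2|}{|\mu-2|}\le|\alpha|.$$
For eigenvalues $\lambda,\lambda'$, the sesquilinear form of $\Q$ satisfies
$$(\lambda+\overline{\lambda'})\Q(y_\lambda,y_{\lambda'})=\lambda^3+\overline{\lambda'}^{\,3}=0.$$
Thus $y_\mu$ contributes nothing, and $\Q(V)=-3\xi^2|\alpha|^2$. The operator $\B$ has the same eigenvectors, and it multiplies $\alpha$ by $(i\xi-2)/(i\xi-4)$, of modulus at least $\frac12$. Therefore
$$8\Q(\B V)-\Q(V)\le-3\xi^2|\alpha|^2\le-c|V|_\tau^2.\qedhere$$
\end{proof}

By \eqref{E:I1}, $V_1-2V_0$ is the transform of $\theta(f-\rho^2)$, whose $L^2$ norm is $O(\eps+\delta\N)$. Combining this with \eqref{E:Eprime}, \eqref{E:Vstar} and Lemmas \ref{L:grow} and \ref{L:form}, we find
\begin{align*}
\int\theta^2E'\,dt&\le-c\N^2+C\big(\eps^2+\delta\N^2+\delta M^{-1/2}\N+\delta^2/M\big)\\
&\le C(\eps^2+\delta^2/M).
\end{align*}
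By \eqref{E:avg} and \eqref{E:window}, $\|\rho(T)\|^2\le C(C_2^{-2}+M^{-1})\delta^2$. For large $M$ and $C_2$ this is at most $\delta^2/4$. Proposition \ref{P:long} is proved.

\subsection{Proof of Theorem \ref{T:global}}\label{S:end}
Consider regular solutions on $[0,T]$ whose data have norm at most $R$ in $\X_T^{-1}$. After scaling by $\lambda$, the data have norm at most $\eps=\lambda^{1/2}R$, and the time interval has length $\lambda^{-3}T$. For small $\lambda$ this length is less than $\eps^{-7}$. By Proposition \ref{P:long}, the solutions are bounded in $C([0,T];H^{-1})$. Together with (F) and $(*)$, this proves the theorem for $-1\le s<-\frac12$.

For $-\frac12\le s<\frac12$ we use nonlinear interpolation, as in \cite{BS76}. Let $s_0=-\frac58$ and $\vartheta=(s-s_0)/3$. Fix data $D\in\X^s_T$, and extend its boundary components by zero to $[0,T+1]$. Let $q$ be the corresponding solution in $Z^{s_0}_{T+1}$.

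The space $\X^s$ is the real interpolation space with indices $(\vartheta,2)$ between $\X^{s_0}$ and the closure of the test data in $\X^{s_0+3}$ \cite[Chapter 1]{LM72}. So there are test data $D_i$ with
$$\|D-D_i\|_{\X^{s_0}}+2^{-i}\|D_i\|_{\X^{s_0+3}}\le c_i2^{-i\vartheta},\qquad(c_i)_{i\ge0}\in\ell^2.$$
The corresponding regular solutions $q_i$ converge to $q$ in $C_tH^{s_0}$, and so are bounded there. By uniqueness, we may apply the Lipschitz bound in (H) on consecutive time intervals. It gives
$$\|q-q_i\|_{C_tH^{s_0}}\lesssim\|D-D_i\|_{\X^{s_0}}.$$
Applied to $q_i(\cdot,t+h)$ and $q_i(\cdot,t)$, with $h\downarrow0$, it also gives
$$\|\partial_tq_i\|_{C([0,T];H^{s_0})}\lesssim\|\partial_tq_i(\cdot,0)\|_{H^{s_0}}+\|D_i\|_{\X^{s_0+3}}.$$
We have
$$\|(v^2)_x\|_{H^{s_0}}\lesssim\|v\|_{L^\infty}\|v\|_{H^{s_0+1}}\lesssim\|v\|_{H^{s_0}}^{31/24}\|v\|_{H^{s_0+3}}^{17/24}.$$
So the equation yields $\|q_i\|_{C([0,T];H^{s_0+3})}\lesssim1+\|D_i\|_{\X^{s_0+3}}$. The decompositions $q=(q-q_i)+q_i$ now show that $q(\cdot,t)$ is bounded in $(H^{s_0},H^{s_0+3})_{\vartheta,2}=H^s(\Omega)$ for $t\le T$.

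We can therefore apply (H) at regularity $s$, on consecutive intervals of a fixed length, to $D$ and to all nearby data. This completes the proof. \qed

\section{Ill-posedness below $H^{-1}$}

We prove Theorem \ref{T:ill}. By scaling we may assume $b-a\ge10$. Let $\eta\in C_c^\infty(\Omega)$ be nonzero with $\|\eta\|$ small, and put
$$w_n=\eta(x)\cos nx,\qquad\phi_n=\partial_xw_n.$$
Then $\|\phi_n\|_{H^{-1}}\le\|\eta\|$, and $\phi_n\to0$ in $H^s$ for every $s<-1$. Let $q_n$ be the regular solutions with initial data $\phi_n$ and zero boundary data, and let $\rho_n$ be their lifts. Suppose that $q_n\to0$ in $\mathcal D'(\Omega\times(0,T))$. We may take $T\le T_0$.

By Proposition \ref{P:apriori}, $\rho_n$ is bounded in $L^\infty_tL^2\cap L^2_tH^1_{\rm loc}$, and $\partial_t\rho_n$ is bounded in $L^2_tH^{-2}_{\rm loc}$. By the Aubin--Lions lemma, a subsequence converges to some $\rho$ in $L^2_tL^2_{\rm loc}\cap C_tH^{-1}_{\rm loc}$. Hence $\M_\kappa\rho(t)=0$ for almost every $t$. For such $t$, the equation bounds $\rho(t)$ in $W^{1,1}_{\rm loc}$, which embeds compactly in $L^2_{\rm loc}$. Letting $t\downarrow0$, we conclude that $\M_\kappa\rho(0)=0$.

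On the other hand,
$$\partial_x(\rho_n(0)-w_n)=-2\kappa\rho_n(0)-\rho_n(0)^2$$
is bounded in $L^1_{\rm loc}$. So $\rho_n(0)-w_n\to\rho(0)$ in $L^2_{\rm loc}$. Since $w_n\rightharpoonup0$ and $w_n^2\rightharpoonup\frac12\eta^2$, it follows that $\rho_n(0)^2\to\rho(0)^2+\frac12\eta^2$ in $\mathcal D'(\Omega)$. Passing to the limit in $\phi_n=\M_\kappa\rho_n(0)$ gives
$$0=\M_\kappa\rho(0)+\tfrac12\eta^2=\tfrac12\eta^2,$$
which is a contradiction. \qed

\end{document}
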